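\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\bp}{\mathbf p}
\newcommand{\II}{\mathrm{II}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cY}{\mathcal Y}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\pf}[1]{\noindent{\it Proof of #1:}\par\smallskip}
\newcommand{\step}[1]{\par\medskip\noindent{\bf Step #1}\par\smallskip}
\newcommand{\fin}{\hfill$\square$\par\medskip}

\title{Energy Quantization for Wave Maps into Arbitrary Closed Manifolds and Applications}
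\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove energy quantization for wave maps in dimension $2+1$, for every closed target and at every energy. When a time-like derivative tends to zero, the maps decompose at most times, strongly in the energy norm, into their weak limit and finitely many Lorentz transforms of harmonic spheres. This gives soliton resolution in the interior of the light cone along a sequence of times, at a singularity or at infinity, with no symmetry of the solution or of the target. Grinis proved this for round spheres and predicted the general case. We replace the conservation laws of the sphere by radiation damping and unique continuation on bubble trees.
\end{abstract}

{\bf A.M.S. Classification:} 35L71, 35B44, 35B60, 58E20, 58J45

\tableofcontents

\section*{Introduction}

A sequence of harmonic maps from a surface with bounded energy can lose compactness by forming harmonic spheres, the {\it bubbles}. These are joined by degenerating annuli, the {\it necks}. The energy is {\it quantized} if none of it remains in the necks.

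Laurain and Rivi\`ere \cite{LaR} proved quantization for general conformally invariant Lagrangians by separating two mechanisms. The angular energy vanishes in the necks for every elliptic system with antisymmetric potential. What may survive is a radial map, modelled on
\begin{equation}\label{model}
x\longmapsto\gamma(q\log|x|),\qquad \gamma\text{ a unit speed geodesic.}
\end{equation}
We call $q$ the {\it charge} of the neck. If the radii of the neck have ratio $e^L$, its energy is $\pi q^2L$. The charge is then removed by the Pohozaev identity. When that identity is perturbed, quantization can fail, as it does for Palais--Smale sequences \cite{Pa}.

We consider the evolution problem for which this question is central. Let $N$ be a closed smooth submanifold of a Euclidean space, with second fundamental form $\II$. A {\it wave map} on an open subset of $\R^{1+2}$ is a smooth $N$-valued solution of
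\[
\Box u=\II(u)(\p^\alpha u,\p_\alpha u),\qquad \Box=-\p_t^2+\Delta .
\]
We write $\p$ for the space-time gradient and $\nabla$ for the spatial one. A {\it soliton} is a Lorentz transform of a non-constant finite energy harmonic map $\R^2\to N$. The soliton resolution conjecture predicts that, at a singularity or at infinite time, a wave map splits into solitons and radiation.

Sterbenz and Tataru \cite{ST1,ST2} showed, for every closed target, that blow-up or failure of scattering produces at least one soliton. For equivariant maps into $S^2$ the conjecture was proved along a sequence of times in \cite{Co,JK} and for all times in \cite{JL}, and several bubbles do occur \cite{HK,KP}. Without symmetry, blow-up into $S^2$ is described in \cite{DJKM} at energies close to that of the ground state. At arbitrary energy, Grinis \cite{Gr} proved that solitons account for all the energy in the interior of the light cone when $N$ is a round sphere. His proof follows Lin and Rivi\`ere \cite{LiR} and uses the conservation laws of the sphere. In the introduction of \cite{Gr} he states that the result should hold for every closed target. We prove that it does. The main result is local.

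\begin{thm}\label{main}
Let $N$ be any closed manifold and $X$ a smooth time-like vector field on an open set $\mathcal O\subset\R^{1+2}$. Let $u_n:\mathcal O\to N$ be wave maps converging weakly to $u_\infty$, with
\[
\int_{\mathcal O}|\p u_n|^2\le E,\qquad \int_{\mathcal O}|Xu_n|^2\longrightarrow0 .
\]
Let $I\times\overline{\mathbb D}\subset\mathcal O$ be a compact cylinder and $\delta>0$. Then there are sets $G_n\subset I$, with $|I\setminus G_n|\le\delta$ for large $n$, with the following property. Every sequence $t_n\in G_n$ has a subsequence $t_n\to t_\infty$ for which there exist $l\ge0$ and
\begin{enumerate}
\item converging sequences of points $a_n^1,\dots,a_n^l$,
\item sequences of scales $\lambda_n^1,\dots,\lambda_n^l$ tending to zero,
\item solitons $\omega^1,\dots,\omega^l$, with $\omega^i$ invariant in the direction $X(t_\infty,a_\infty^i)$,
\end{enumerate}
such that, with $\omega_n^i(t,x)=\omega^i\big((t-t_n)/\lambda_n^i,(x-a_n^i)/\lambda_n^i\big)$,
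\[
\p u_n(t_n)-\p u_\infty(t_\infty)-\sum_{i=1}^l\p\omega_n^i(t_n)\longrightarrow0\quad\text{in }L^2_{loc}(\mathbb D).
\]
\end{thm}

Its application to a single solution covers both a singularity, placed at the origin with time reversed, and a global solution.

\begin{thm}\label{cone}
Let $N$ be any closed manifold. Let $u$ be a wave map on the cone $\{|x|\le t\}$, for $0<t\le1$ (resp.\ $t\ge1$), with bounded energy on the time slices. Then there are times $t_n\to0$ (resp.\ $t_n\to\infty$), an integer $l\ge0$, solitons $\omega^1,\dots,\omega^l$ with velocities $b_i$, points $a_n^i$ with $a_n^i/t_n\to b_i$, and scales $\lambda_n^i=o(t_n)$, such that
\[
\Big\|\p u(t_n)-\sum_{i=1}^l\p\omega_n^i(t_n)\Big\|_{L^2(|x|\le\gamma t_n)}\longrightarrow0\qquad\text{for every }\gamma<1 .
\]
\end{thm}

This is not the full conjecture. We make no claim about the region $|x|/t\to1$, about all times, or about uniqueness of the solitons, which fails for general targets \cite{EM}.

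The obstacle for a general target is the charge. If $u$ looks like \eqref{model} near $\p B_r$, the Pohozaev identity becomes
\[
\frac d{dt}\int_{B_r}u_t\cdot(x\cdot\nabla u)=\pi q^2-\int_{B_r}|u_t|^2 .
\]
So a kinetic energy of order $1/L$, carried by oscillations of the bubbles, could hold open a neck with energy of order one. In the elliptic counterpart of theorem~\ref{main}, due to Naber and Valtorta \cite{NV}, the two terms on the right have the same sign. On a sphere, a conservation law controls the charge. Here we have to show that the oscillations cannot last.

The proof has three parts. We first show that a bubble tree which is slow on average is slow at every polynomially smaller scale (section~\ref{s2}). We then show that its oscillations are radiated away to arbitrary polynomial accuracy. This rests on an estimate for wave systems with antisymmetric potential, which is uniform as the tree degenerates and makes no assumption on the smallest bubbles (sections~\ref{s3} and \ref{s41}). Finally, unique continuation shows that a slow tree inside a charged neck is static (section~\ref{s42}). The Pohozaev identity then applies, and an induction on the energy removes the charge (section~\ref{s5}).

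Several ideas are borrowed. The dichotomy of section~\ref{s2} is a three annuli argument in the manner of Simon \cite{Si}. Our multiplier is of interaction Morawetz type \cite{CKSTT}, and section~\ref{s41} uses Bony's paralinearization \cite{Bo} in the time variable. The principle that non-stationary motion must radiate underlies \cite{SW} and \cite{DKM}.

\section{Small energy wave maps and standard estimates}

{\bf Notation:} We set $Q_r(t,x)=(t-r,t+r)\times B_r(x)$ and $\A_r=B_{2r}\setminus B_r$. We write $u[t]=(u(t),u_t(t))$ and $\cH^s=H^s\times H^{s-1}$, and $\pi$ is the nearest point projection onto $N$. Exponents denoted by $c$ are positive, may decrease from line to line, and {\it depend only on $N$ and on the energy bound}. Constants $C$ may depend on all fixed parameters, but never on $u$ or on the small parameter $h$ introduced below.

\medskip
Let $e=\frac12|\p u|^2$, $\bp=u_t\cdot\nabla u$ and $T_{ij}=\p_iu\cdot\p_ju-\frac12\delta_{ij}(|\nabla u|^2-|u_t|^2)$. Then
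\begin{equation}\label{cons}
\p_te=\dv\bp,\qquad\p_t\bp_j=\p_iT_{ij},\qquad T_{ii}=|u_t|^2 .
\end{equation}
With $S=t\p_t+x\cdot\nabla$ and $\varsigma=\sqrt{t^2-|x|^2}$, it follows that
\begin{equation}\label{mono}
\p_t\frac{te+x\cdot\bp}{\varsigma}-\p_i\frac{t\bp_i+x_jT_{ij}}{\varsigma}=-\frac{|Su|^2}{\varsigma^3}.
\end{equation}

\begin{thm}[\cite{Tao,Tat}, see {\cite[Theorem 1.1]{ST2}} and \cite{ST1}]\label{small}
Smooth data of sufficiently small energy $\mathsf e$ have a global smooth solution, and $\p u$ is bounded by $C\sqrt{\mathsf e}$ in $\dot X^{0,1/2}_\infty$. The flow extends continuously to small finite energy data. It is Lipschitz for the $\dot H^s\times\dot H^{s-1}$ distance when $s<1$ is close to $1$.
\end{thm}

Fix a small $\eps_0$, below the energy of every soliton. Let $u$ be a wave map on $Q_1$ with energy $\mathsf e\le\eps_0$ on $B_1$ at $t=0$, and let $\kappa=\|u_t\|_{L^2(Q_{1/4})}$. After extending the data, the $\dot X^{0,1/2}_\infty$ bound gives
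\begin{equation}\label{box}
\|\Box u\|_{H^{-4/5}(Q_{1/4})}\le C\sqrt{\mathsf e}.
\end{equation}
Since $(\p_t^2+\Delta)u=\Box u+2\p_tu_t$, elliptic regularity gives on $Q_{1/5}$
\begin{equation}\label{split}
u=u'+u'',\qquad\|\p u'\|_{H^{1/5}}\le C\sqrt{\mathsf e},\qquad\|u''\|_{H^1}\le C\kappa .
\end{equation}
By interpolation, for every $\eta>0$ and every constant $\bar u$,
\begin{equation}\label{cacc}
\|\p u\|^2_{L^2(Q_{1/5})}\le\eta\,\mathsf e+C_\eta\big(\kappa^2+\|u-\bar u\|^2_{L^2(Q_{1/5})}\big).
\end{equation}

\begin{lemma}\label{harm}
In this situation there is a harmonic map $v$ on $B_{1/10}$ with $|\nabla^kv|\le C_k\sqrt{\mathsf e}$ for $k\ge1$ and
\[
\sup_{|t|\le1/10}\|u[t]-(v,0)\|_{\cH^1(B_{1/10})}\le C\kappa^c .
\]
\end{lemma}

\pf{lemma~\ref{harm}}
We may assume that $\kappa$ is small. A smooth time average of $u'$ is H\"older continuous and within $C\kappa$ of $u$ in $L^2$, so it is uniformly close to $N$. Let $f$ be its projection. Then $\|\nabla f\|_{H^{1/5}}\le C\sqrt{\mathsf e}$, and $\|u-f\|_{H^1}\le C\kappa^{1/6}$ by interpolation. Average the equation in time and use $|\nabla f|^2\in L^{5/4}$. The tension of $f$ is then $O(\kappa^c)$ in $H^{-2}$. It is bounded in $H^{-4/5}$, hence $O(\kappa^c)$ in $H^{-9/10}$.

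The image of $f$ lies in a chart. As $\mathsf e$ is small, the contraction principle in $H^{11/10}$ gives a harmonic map $v$ with the boundary values of $f$ and $\|v-f\|_{H^{11/10}}\le C\kappa^c$. This proves the estimate in $L^2_t$. Finally, for a cut-off $\chi(x)$, the time derivative of $\int\chi|\p(u-v)|^2$ is $O(\|u_t(t)\|_{L^2})$ by \eqref{cons}.\fin

For $v$ with values in $N$, let $\mathsf P$ be the projection onto $T_vN$. We set
\[
\cL_v=-\p_t^2+D_jD_j+\mathcal V,\quad D=\nabla+\Omega,\quad\Omega=[\mathsf P,\nabla\mathsf P],\quad\mathcal V\phi=R^N(\mathsf P\phi,\p_jv)\p_jv .
\]
The potential $\Omega$ is antisymmetric. When $v$ is harmonic, the linearized wave map equation at $v$ is $\cL_v\phi=0$.

\begin{thm}[\cite{KS}, {\cite[Theorem 2 and the remark after it]{Se}}]\label{sub}
Let $s>1$. For $|t|\le1$ the wave map flow is defined and smooth on a neighbourhood of the constants in $\cH^s$. There, higher Sobolev norms of the solution are bounded linearly by those of the data.
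\end{thm}

The next lemma combines the two theorems into a linearization in a weak norm. We write $Y=\cH^0$ and $\|\phi\|_{\cY}=\sup_{|t|\le1}\|\phi[t]\|_{Y(B_1)}$.

\begin{lemma}\label{flow}
Given $\gamma\in(0,\frac14)$ and $k\in\mathbb N$, there is $\sigma>0$ with the following property. Let $v$ be harmonic on $B_8$ with $|\nabla v|\le\sigma$, let $\mu\ge1$, and let $\delta\mu^\gamma\le\sigma$. There is a map $\cS$ from the ball of centre $(v,0)$ and radius $\delta$ in $\cH^1(B_6)$ to wave maps on $Q_1$, and there is a linear map $\Lambda$, such that:
\begin{enumerate}
\item[(a)] $\cL_v\Lambda g=0$, $\|\Lambda g\|_{\cY}\le C\|g\|_Y$, and
$\|\cS g-\cS g'-\Lambda(g-g')\|_{\cY}\le C\delta\mu^\gamma\|g-g'\|_Y$;
\item[(b)] for $j\le k$ the $j$-th derivative of $\cS:\cH^1\to\cY$ is bounded by $C\mu^{\gamma j}$, and $\|(\cS g)[t]\|_{\cH^j}\le C_j(1+\|g\|_{\cH^j})$ for all $j\ge2$;
\item[(c)] if $g=u[0]$ for a wave map $u$ on $Q_6$, then $\|\cS g-u\|_{\cY}\le C\mu^{-c}$.
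\end{enumerate}
\end{lemma}

\pf{lemma~\ref{flow}}
Extend $v|_{B_7}$ to a map $v^*$ which is $O(\sigma)$-close to a constant and is constant outside $B_8$. Let $\chi\in C_c^\infty(B_6)$ equal $1$ on $B_5$, let $S_\mu$ be a mollifier at scale $1/\mu$, and set $\Pi(f,f')=(\pi(f),d\pi(f)f')$. Let $\cS g$ be the wave map with data
\[
g^*=\Pi\big((v^*,0)+S_\mu\chi(g-(v,0))\big),
\]
and let $\Lambda=d\cS(v,0)$. The operator $S_\mu\chi:\cH^1\to\cH^{1+\gamma}$ has norm $O(\mu^\gamma)$, so theorem~\ref{sub} gives (b).

For data $g$ near the constants in $\cH^{1+\gamma}$, let $K_g(t)(a,b)=(\phi,D_t\phi)(t)$, where $\phi$ solves the linearized equation with $(\phi,D_t\phi)(0)=(\mathsf Pa,\mathsf Pb)$. By theorem~\ref{sub}, $K_g(t)$ is a Lipschitz function of $g$ as an operator on $\cH^{1+\gamma}$. The form $\int\phi\cdot D_t\psi-D_t\phi\cdot\psi$ is conserved, so the adjoint of $K_g(t)$ for this form is $K_{g(t)}(-t)$. The form identifies the dual of $\cH^{1+\gamma}$ with $\cH^{-\gamma}$. Hence $K_g(t)$ is also Lipschitz in $g$ on $\cH^{-\gamma}$, and on $Y$ by interpolation. The same holds for $d\Pi$ and for the passage between $\phi_t$ and $D_t\phi$, because $H^{1+\gamma}\cdot H^{-1}$ and $H^\gamma\cdot L^2$ embed in $H^{-1}$. Thus $\|d\cS(g)-\Lambda\|_{Y\to\cY}\le C\delta\mu^\gamma$, which gives (a).

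For (c) we may take $\mu$ large. On $B_4$, the difference $g^*-u[0]$ is small in $\cH^1$ and $O(\mu^{-c})$ in $Y$. On some circle of radius in $[3,4]$, its first component is bounded in $H^1$ and $O(\mu^{-1})$ in $L^2$. Interpolate linearly across a layer of width $1/\mu$ and project. This gives data of small energy, equal to $u[0]$ inside the circle and to $g^*$ outside the layer. They differ from $g^*$ by $O(\mu^{-c})$ in $\dot H^s\times\dot H^{s-1}$. Theorem~\ref{small} and finite speed of propagation conclude the proof.\fin

\section{Excess type lemmas}\label{s2}

We measure the distance from a point mass at rest by
\[
K(r)=\frac1r\int_{Q_r}|u_t|^2,\qquad H(r)=\frac1{r^3}\int_{Q_r}|x|^2e .
\]
Test $\p_t^2e=\p_i\p_jT_{ij}$ against $|x|^2$ times cut-offs in $t$ and in $x$. This gives
\begin{equation}\label{KH}
K(r)\le CH(2r).
\end{equation}

\begin{lemma}\label{gap}
Let $0<\eps<1$. For $R$ large, no wave map on $Q_R$ has $0<H(1)\le1/R$ and satisfies one of the following for all $\rho\in[1/R,R]$:
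\begin{enumerate}
\item[(i)] $H(\rho)\le\max(\rho^{3/2},\rho^{-3/2})H(1)$ and $K(\rho)\le H(1)/R$;
\item[(ii)] $H(\rho)\le\max(\rho^{-\eps},\rho^{-3/2})H(1)$.
\end{enumerate}
\end{lemma}

\pf{lemma~\ref{gap}}
Take counterexamples $u_n$ with $R\to\infty$, and write $H_n=H(1)$. After subtracting constants, $w_n=u_n/\sqrt{H_n}$ converges weakly in $H^1_{loc}$, off the axis $x=0$, to a free wave $w$. Let $G\ge0$ be the limit of the matrix measures $\p(w_n-w)\otimes\p(w_n-w)$ off the axis. By \eqref{box}, $\Box w_n$ is compact in $H^{-1}_{loc}$, so the Minkowski trace of $G$ vanishes. Therefore $|G|\le CG_{00}$, and $G$ is divergence free by \eqref{cons}.

\step{1: The energy off the axis is $o(H_n)$.}
In case (i), $w_t=0$ and $G=0$. The bounds on $H$ leave only $w=\text{const}+q\log|x|$. Test the second law in \eqref{cons} against $\chi(t)\zeta(|x|)x$. The terms containing $u_t$ are $o(H_n)$, so $\int\chi\,\zeta'|q|^2/|x|=0$, and $q=0$.

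In case (ii), \eqref{KH} gives $\int_{Q_\rho}|w_t|^2+G_{00}(Q_\rho)=o(\rho)$ as $\rho\to\infty$. Test $\dv G=0$ against $f(|x|)x/|x|$, cut off at scale $\rho$. Here $f$ is bounded, vanishes on $[0,a]$, and has $f'>0$ beyond $a$. As $\rho\to\infty$ we find that the spatial trace of $G$ vanishes for $|x|>a$. So $G=0$.

Since $w_t\in L^2_{loc}(\R^3)$, we have $\Box w_t=m(t)\delta_{x=0}$. Test this against $\int\hat k(\tau)e^{i\tau t}J_0(\tau|x|)\,d\tau$, cut off at scale $\rho$, where $\hat k\in C_c^\infty(\R\setminus\{0\})$. This function is a free wave of finite energy, so the left side is $O(\rho^{-1/2}\|w_t\|_{L^2(Q_\rho)})=o(1)$. Hence $m$ is a polynomial. Testing against cut-offs at scale $\rho$ alone gives $m=0$. Testing in the same way against retarded solutions with test function sources gives $w_t=0$. So $w$ is harmonic, and the bounds on $H$ force it to be constant.

By the local energy inequality, the energy off the axis is $o(H_n)$ locally uniformly in time.

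\step{2: The axis.}
Let $\zeta$ be a cut-off supported in $B_{1/2}$, and set $I(t)=\int\zeta|x|^2e$ and $k(t)=\int\zeta|u_t|^2$. Then $|I'|\le C\sqrt{Ik}+o(H_n)$. Since $\int_{-\rho}^\rho I\le(\rho^{3/2}+o(1))H_n$, there are times $t_n\to0$ with $I(t_n)=o(H_n)$. If $\int_{-1}^1k=o(H_n)$, we obtain $H(1)=o(H_n)$, a contradiction. This settles case (i).

In case (ii), translate $t_n$ to $0$. For $a=1,2$, let $S_a$ and $\varsigma_a$ have their vertex at $(-a,0)$, and set
\[
\Theta_a(t)=\int\zeta\Big(\frac{(t+a)e+x\cdot\bp}{\varsigma_a}-e\Big).
\]
By \eqref{cons}, \eqref{mono} and step 1,
\[
\int_0^t\!\!\int\zeta\,\frac{|S_au|^2}{\varsigma_a^3}=\Theta_a(0)-\Theta_a(t)+o(H_n).
\]
We have $|\Theta_a(t)|\le C(I/t^2+k)$, whose mean on $[\rho,2\rho]$ is at most $C\rho^{-\eps}H_n$. Add the same identity for $u(-t,x)$. The terms $x\cdot\bp$ at $t=0$ cancel, and what is left there is $O(I(0))$. So the left sides are $o(H_n)$ on bounded intervals. As $S_2-S_1=\p_t$, we get $\int_{-2}^2k=o(H_n)$.\fin

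\begin{lemma}\label{decay}
There is $\eta_0>0$ such that, if $H\le\eta_0$ and $K\le\kappa$ on $[r_0,r_1]$, then on this interval
\begin{equation}\label{d1}
H(r)\le C\big(\kappa+(r_0/r)^{3/2}+(r/r_1)^{3/2}\big).
\end{equation}
If moreover $\kappa\le\kappa(\eps)$, then for $r_0\le r\le r'\le r_1$
\begin{equation}\label{d2}
H(r)\le C_\eps\big((r_0/r)^{3/2}+(r'/r)^\eps H(r')\big).
\end{equation}
\end{lemma}

\pf{lemma~\ref{decay}}
Maximize the ratio of $H$ to the bracket in \eqref{d1}. If the maximum is large, it is attained far from both ends, at a radius where $\kappa\ll H$. Rescaling contradicts lemma~\ref{gap}(i). For \eqref{d2}, maximize the corresponding ratio on $[r_0,r']$. A large maximum is again far from both ends, since $H(r)\le(r'/r)^3H(r')$. There $H$ is as small as we wish by \eqref{d1}, contradicting lemma~\ref{gap}(ii).\fin

Until the end of section~\ref{s4} we assume that $h$ is small and that
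\begin{equation}\label{hyp}
u\text{ is a wave map on }Q_{100},\qquad\sup_t\int e\le E,\qquad\int_{Q_{100}}|u_t|^2\le h .
\end{equation}

\begin{lemma}\label{burst}
For every $F$, if $h\le h(F)$, then $K(r)\le h^c$ about every point of $Q_{50}$ and for all $r\in[h^F,10]$. The exponent $c$ does not depend on $F$.
\end{lemma}

\pf{lemma~\ref{burst}}
By continuity it suffices to improve the bound $K\le h^c$, assumed on $[r_*,10]$ for some $r_*\ge h^F$. By \eqref{cons},
\begin{equation}\label{slice}
H(r)\le Cr^{-2}\int_{B_{2r}}|x|^2e(0,x)\,dx+C\sqrt{K(2r)} .
\end{equation}
The first term has dyadic sum at most $CE$. So, apart from boundedly many dyadic scales, $[r_*,10]$ is a union of at most $J_1(E)$ intervals $[r_0,r_1]$ on which $H\le\eta_0$.

Suppose $K(r_1)\le\kappa$, where $\kappa$ is a power of $h$. Trivially $K\le\kappa^{1/2}$ on $[r_1\kappa^{1/2},r_1]$. If $r_0<r_1\kappa^{1/2}$, then \eqref{d1} gives $H(r')\le C\kappa^{3/8}$ at $r'=r_1\kappa^{1/4}$. Apply \eqref{d2} with $\eps$ so small that $h^{-F\eps}\kappa^{3/8}\le\kappa^{3/10}$. We get $H\le C\kappa^{3/10}$ on $[r_0\kappa^{-1/5},r']$. By \eqref{KH} and the trivial bound, $K\le C\kappa^{1/10}$ on $[r_0,r_1]$. Crossing the intervals one after the other gives $K\le h^{11^{-J_1}}$. Any $c<11^{-J_1}$ therefore works.\fin

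\section{Uniform linear estimates on degenerating backgrounds}\label{s3}

\subsection{The background}

Fix a large $F$. Let $d_0(t,x)\le1$ be the radius of the disc about $x$ on which $e(t)+\eps_0$ has integral $\eps_0$. On $Q_{20}$ we define the {\it regularity scale}
\[
d(t,x)=\max\Big(h^F,\ \inf_{|s|\le20}\big(d_0(s,x)+h^c|t-s|\big)\Big),
\]
with $c$ less than a third of the exponent in lemma~\ref{burst}. Let $\bar e$ and $\bar\bp$ be the time mollifications of $e+\eps_0$ and $\bp$ at scale $h^F$. We increase $E$ so that $\int\bar e\le E$. By lemma~\ref{burst}, the energy flux at scale $r$ during a time $rh^{-c}$ is $o(1)$. Hence
\begin{equation}\label{D1}
|\nabla d|\le1,\qquad|\p_td|\le h^c,\qquad\int_{B_{2d(t,x)}(x)}\bar e(t)\ge\eps_0/2 .
\end{equation}

At a fixed time, choose $a_1$ minimizing $d$. Then choose $a_{i+1}$ minimizing $d$ among the points with $10\,d(x)\le\min_{k\le i}|x-a_k|$, and put $\lambda_i=d(a_i)$. The discs $B_{2\lambda_i}(a_i)$ are disjoint, so there are at most $J=2E/\eps_0$ of them. Moreover
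\begin{equation}\label{D2}
d(x)\approx\min_i(\lambda_i+|x-a_i|),\qquad d\approx\lambda_i\ \text{ on }B_{2\lambda_i}(a_i).
\end{equation}

We cover $\{d\ge2h^F\}$ with bounded overlap by {\it Whitney cubes} $Q=Q_{\sigma d(p)}(p)$, where $\sigma$ is a small constant. We write $d_Q=d(p)$, and $\chi_Q$ is a partition of unity. Only $O(|\log h|)$ cubes meet a time slice. {\it Scaled} norms on $Q$ are taken after dilating $d_Q$ to $1$.

By lemmas~\ref{harm} and \ref{burst} there are harmonic maps $v_Q$ with
\begin{equation}\label{D3}
\|u[t]-(v_Q,0)\|_{\cH^1}\le h^c\quad\text{near $Q$, in scaled norms.}
\end{equation}
Neighbouring $v_Q$ are $O(h^c)$-close in every $C^k$. Chaining them, and decreasing $c$, we see that \eqref{D3} persists for a time $h^{-c}d_Q$. Using a fixed absolute value of $\sigma$, put $v=\pi(\sum\chi_Qv_Q)$. It is $O(h^c)$-close to $v_Q$ in every scaled $C^k$ norm. Finally, \eqref{D3}, together with lemma~\ref{burst} on $\{d\le2h^F\}$, gives
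\begin{equation}\label{D4}
\p_t\bar e=\dv\bar\bp,\qquad|\bar\bp|\le\bar e,\qquad\int|\bar\bp(t)|\,dx\le h^c .
\end{equation}

\subsection{A Carleman estimate}

The weight is the logarithmic potential of the energy. Let $\eta>0$ be small, let $x_0\in B_3$, and suppose that $d(t,x_0)\le T\le\frac1{100}$. With $\chi\in C_c^\infty(B_{30})$ equal to $1$ on $B_{20}$, set
\begin{align*}
\Psi(t,x)&=M\int\log\frac{|x-y|^2+d(t,y)^2}{T^2}\,\chi\Big(\frac{y-x_0}T\Big)\bar e(t,y)\,dy,\\
\varrho^2&=|\nabla v|^2+T^{-2}+h^{2\eta}\sum_i(\lambda_i^2+|x-a_i|^2)^{-1}.
\end{align*}
Note that $|x-y|+d(y)\ge d(x)$. By \eqref{D1}, \eqref{D2} and \eqref{D4}, on $B_{2T}(x_0)$ we have
\begin{equation}\label{weight}
(d/T)^{2ME}\lesssim e^\Psi\lesssim(d/T)^{M\eps_0},\qquad|\p_t\Psi|\le Ch^c/d,\qquad\varrho\gtrsim h^\eta/d .
\end{equation}

\begin{lemma}\label{carl}
Let $M\ge M_0(C_0,E,N)$. Let $\phi$ be compactly supported in $B_{2T}(x_0)\cap\{d>2h^F\}$ and satisfy $|\Delta\phi|\le C_0(\varrho|\nabla\phi|+\varrho^2|\phi|)+|f|$. Then
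\[
\int\big(\varrho^2|\nabla\phi|^2+\varrho^4|\phi|^2\big)e^\Psi\le C\int|f|^2e^\Psi .
\]
\end{lemma}

\pf{lemma~\ref{carl}}
Let $\beta=\sum\lambda_i^2(\lambda_i^2+|x-a_i|^2)^{-2}$. We have
\[
\Delta\Psi=4M\int\frac{d(y)^2}{(|x-y|^2+d(y)^2)^2}\,\chi\,\bar e\,dy\gtrsim M\big(|\nabla v|^2+\beta-Ch^cd^{-2}-CT^{-2}\big).
\]
The term $|\nabla v|^2$ comes from \eqref{D3} and the interior estimate for $v_Q$, and $\beta$ from \eqref{D1} and \eqref{D2}. Add to $\Psi$ the logarithmic potential of $CM(\varrho^2-|\nabla v|^2)\mathbf 1_{B_{2T}(x_0)}$, which has bounded oscillation. The result $\widetilde\Psi$ satisfies $\Delta\widetilde\Psi\gtrsim M(\varrho^2+\beta)$.

The section $\p_zv$ of $v^*TN\otimes\mathbb C$ is holomorphic up to $O(h^c)$ in scaled $C^1$, and the curvature of this bundle is $O(|\nabla v|^2)$. Bochner's formula gives
\[
|\nabla v|^2\Delta\log|\nabla v|^2\ge-C|\nabla v|^4-Ch^cd^{-4}.
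\]
For positive functions, $(\sum f_i)\Delta\log\sum f_i\ge\sum f_i\Delta\log f_i$. Hence $\Delta\log\varrho^2\ge-C(\varrho^2+\beta)$.

Now use the classical inequality $4\int|\p_{\bar z}g|^2e^\psi\ge\int\Delta\psi\,|g|^2e^\psi$. Apply it to the real components of $\phi$, first with $(g,\psi)=(\p_z\phi,\widetilde\Psi)$ and then with $(\phi,\widetilde\Psi+\log\varrho^2)$. We obtain
\[
\int|\Delta\phi|^2e^{\widetilde\Psi}\gtrsim M\int\big(\varrho^2|\nabla\phi|^2+\varrho^4|\phi|^2\big)e^{\widetilde\Psi},
\]
with a constant independent of $M$. A large $M$ absorbs the lower order terms.\fin

\subsection{Local energy estimate with unknown sources}

Let $h^{-1}\le\nu\le h^{1-F}$. In this subsection we dilate space-time by $\nu$, together with $d$, $v$ and the measure $\bar e\,dx$, so that the frequency $\nu$ becomes $1$. For $\rho=h^\eps$ put
\[
\|f\|_*^2=\int_{\{d\ge\rho\}}\frac{|f|^2}{d}\,dx\,dt .
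\]
In the next statement no equation is assumed in the tubes $\{d<\rho\}$.

\begin{prop}\label{lin}
For every $\eta>0$ there is $\theta\in(0,\frac12)$ such that the following holds for each sufficiently small $\eps$, once $h$ is small. Let $W$ be smooth on $\{d\ge\rho\}$ and vanish outside the dilate of $Q_2$. Let $|w|\le C$, and let the time spectrum of $w$ lie in $\{\frac14\le|\tau|\le4\}$. Then $\|\mathbf 1_{\{d\ge\rho^\theta\}}w\|_*\le h^{-\eta}\mathcal E$, where
\[
\mathcal E=\|d\,\cL_vW\|_*+\|W-w\|_*+\|\p_t(W-w)\|_*+h^c\big(\|W\|_*+\|\p W\|_*\big)+O(h^\infty).
\]
\end{prop}

\pf{proposition~\ref{lin}}
We write $\cA$ for any quantity bounded by $C\rho^{-C'}\mathcal E^2$ with $C'$ absolute. This absorbs powers of $|\log h|$. For dyadic $r\ge1$ let
\[
\ell(r)=\frac1r\int_{\{r\le d\le2r\}}|W|^2+|\p W|^2,\qquad\cN=\sup_{r\ge1}\ell(r).
\]
Our aim is $\cN\le\cA$.

\step{1: A Morawetz estimate.}
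Let $Z$ be $W$ cut off smoothly from $\{d\ge2\}$ to $\{d\ge1\}$. With a cut-off $\chi$ at the largest scale, set
\[
\xi(t,x)=\int\frac{x-y}{\big(|x-y|^2+(d(t,y)+r)^2\big)^{1/2}}\,\chi(y)\bar e(t,y)\,dy .
\]
This is the gradient of a convex function, and $\nabla\xi\gtrsim1/r$ on $\{d\le8r\}$ by \eqref{D1}. Moreover $|\nabla^k\xi|\le Cd^{-k}$, and $|\p_t\nabla^k\xi|\le Ch^cd^{-1-k}$ by \eqref{D4}. Since $\Omega$ is antisymmetric, so is $\xi\cdot D+\frac12\dv\xi$. Using it as a multiplier gives
\begin{align*}
\frac1r\int_{\{d\le8r\}}|DZ|^2&\le C\int|\cL_vZ|\Big(|DZ|+\frac{|Z|}d\Big)+\Big(\frac{h^c}d+\frac1{d^2}\Big)\big(|Z|^2+|\p Z|^2\big)\\
&\le C\sum_{s\ge1}\frac{\ell(s)}s+\sqrt{\cA\cN}+\cA .
\end{align*}
Multiplying the equation by $W$ times a cut-off to $\{d\approx r\}$ compares $\int|W_t|^2$ and $\int|DW|^2$ there, in both directions. Each of $w$ and $w_t$ is the time convolution of the other with a Schwartz function. As $|\p_td|\le h^c$, this compares $\int|W|^2$ and $\int|W_t|^2$. So the last bound holds for $\ell(r)$. Absorbing the large $s$, we find a constant $R_0$ with
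\begin{equation}\label{near}
\cN\le C\int_{\{1/4\le d\le R_0\}}|W|^2+\cA .
\end{equation}

\step{2: Propagation towards the tubes.}
Split time into intervals $I$ of length $\mathcal T=h^{-c}$, and take cut-offs $\chi_I$ supported in $2I$ with $\sum\chi_I^2=1$. For $c$ small, $d$ and the coefficients vary on $3I$ by a relative amount $h^c/d$. Let $\cL_I$ be the spatial part of $\cL_v$ at the centre of $I$, and put
\[
\phi_{I,\tau}=\int e^{-i\tau t}\chi_IW\,dt .
\]
By the {\it total} of a quantity we mean its sum in $I$ and its integral in $\tau$. For fixed $R$, the total of $\int_{\{2\rho\le d\le R\}}|(\cL_I+\tau^2)\phi_{I,\tau}|^2$ is $\cA$. So is the total of $\int_{\{2\rho\le d\le R\}}|\phi_{I,\tau}|^2$ over $|\tau|\notin[\frac18,8]$, and we discard those $\tau$.

By \eqref{D2}, $\{d\le1\}$ is covered by $J$ discs of bounded radius with $d\ge2$ near their boundaries. On each disc, apply lemma~\ref{carl} to $\phi_{I,\tau}$, cut off at the boundary and at $d\approx\rho$, with $M=(5+1/\eps)/\eps_0$. By \eqref{weight} the inner cut-off term carries a factor $\rho^{M\eps_0-4}\le h$, so its total is $\cA$. Therefore
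\begin{equation}\label{doub}
\int_{\{r\le d\le1\}}|W|^2\le Cr^{-2ME}(\cN+\cA)\qquad\text{for }8\rho\le r\le1 .
\end{equation}
At $r=\rho^\theta$ the loss is at most $h^{-12E\theta/\eps_0}$, whatever $\eps$ is. This fixes $\theta$, and it remains to prove $\cN\le\cA$.

\step{3: Rays which avoid the tubes.}
A {\it site} is a pair $(I,a)$, where $a$ is one of the points $a_i$ at the centre of $I$ with $\lambda_i\le CR_0$. Let $g\in C^\infty(S^1)$ and $\vartheta>0$. We consider the sites for which the directions from $a$ to the other $a_i$ are at distance at least $\vartheta$ from the support of $g$.

Use polar coordinates $(r,\alpha)$ about $a$, and $s=t-r\in3I$. By \eqref{D1} and \eqref{D2}, $d\approx r$ when $r\ge1$ and $g(\alpha)\ne0$. Let $\psi=\sqrt r\,W$, and let $\mathcal D=\p_r+\Omega_r$, with $\p_r$ taken at fixed $s$. Then
\[
\sqrt r\,\cL_vW=\mathcal D(\mathcal D-2\p_s)\psi+r^{-2}\big(D_\alpha^2+\tfrac14\big)\psi+\mathcal V\psi .
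\]
Fix $R\ge2$. Let $O$ solve $\mathcal DO=0$, with $O=\mathrm{Id}$ at $r=R$. It is orthogonal, and $|\p_\alpha^kO|\le C\log^kr$. Set
\[
\mathcal F(s,r)=\int g\,O^T(\mathcal D-2\p_s)\psi\,d\alpha ,
\]
which vanishes for large $r$. Let $\Sigma_r$ be the part of the shell $\{s\in3I,\ g\ne0\}$ at radius comparable to $r$. Integrate $\p_r\mathcal F$, moving the angular derivatives onto $gO^T$. We get
\[
\|\mathcal F(\cdot,R)\|_{L^2(3I)}\le C\sum_{r\ge R}\Big(r^{1/2}\|\cL_vW\|_{L^2(\Sigma_r)}+r^{-3/2}\log^2r\,\|W\|_{L^2(\Sigma_r)}\Big).
\]

The shells of different sites have bounded overlap. Indeed, the sites whose shells contain a given point lie on its backward light cone, thickened by $C\mathcal T$. The flux of $\bar e$ through this cone, averaged over the thickness, is bounded by $CE$. Its density is non-negative, and each site contributes $\gtrsim\eps_0$ to it by \eqref{D1} and \eqref{D4}. Summing over the sites and taking the Fourier transform, we find that
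\begin{equation}\label{flux}
\Big|\int_{r=R}g\,(D_r\mp i\tau)(\sqrt r\,\phi_{I,\tau})\,d\alpha\Big|^2\quad\text{has total at most }C_{g,\vartheta}R^{-3/2}\cN+\cA .
\end{equation}
The second sign is obtained by reversing time.

\step{4: Compactness.}
Suppose that $\cA=o(\cN)$ along a sequence $h\to0$. By \eqref{near}, the quantity
\[
\mathsf n=\int_{B_{CR_0}(a)\cap\{d\ge1/8\}}|\phi_{I,\tau}|^2
\]
has total $\gtrsim\cN$ over the sites. We use an elementary selection principle. If non-negative functions $y_k$ have totals at most $C_k$ times that of $\mathsf n$, and $\sum\beta_k^{-1}\le1$, then at some point $\mathsf n>0$ and $y_k\le\beta_kC_k\mathsf n$ for all $k$.

Apply it to the following quantities, for dyadic $R$ and for $(g,\vartheta)$ in a countable dense family, using more and more of them as $h\to0$:
\begin{itemize}
\item $\int|\phi_{I,\tau}|^2$ on $B_R(a)\cap\{d\ge1/R\}$, with total $C_R\cN$ by \eqref{doub};
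\item $\int|(\cL_I+\tau^2)\phi_{I,\tau}|^2$ on the same set, with total $o(\cN)$;
\item $\int|\phi_{I,\tau}|^2$ on $B_R(a)\cap\{d\ge2\}$, with total $CR\,\cN$;
\item the fluxes \eqref{flux}.
\end{itemize}
We take weights $\beta_k$ of order $\log^2R$.

Translate the selected site to the origin, normalize $\mathsf n=1$, and pass to a subsequence. Away from a finite set, $v$ converges smoothly to a harmonic map $v_\infty$ of finite energy. So $|\nabla^kv_\infty|\le C|x|^{-1-k}$ at infinity \cite{SU}. By elliptic regularity, $\phi_{I,\tau}$ converges there to a non-zero solution of $(D_jD_j+\mathcal V+\tau^2)\phi=0$, with $\tau\ne0$. It satisfies the hypotheses of lemma~\ref{rellich}, so it vanishes near infinity. The complement of a finite set is connected, so $\phi=0$ by unique continuation. This is a contradiction.\fin

\section{Radiation damping}\label{s4}

\subsection{Wave maps are slow in most time windows}\label{s41}

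\begin{prop}\label{slow}
For every $A\ge1$ there are $L$, $F$ and $\eps>0$ such that the following holds under \eqref{hyp}, for $h$ small, with $r=h^L$ and $m=\lfloor A/\eps\rfloor$. There is a set of times $\mathcal Z$, made of at most $h^A/r$ intervals of length $r$, with this property. If $p\in Q_{1/2}$ has its time outside $\mathcal Z$ and $d(p)\le r$, there is a smooth map $U:Q_r(p)\cap\{d\ge h^Ar\}\to N$ such that, in scaled norms on each Whitney cube,
\begin{gather*}
\|U-u\|_{L^2}+\|\Box U-\II(U)(\p^\alpha U,\p_\alpha U)\|_{C^m}\le h^A,\\
\|U-v\|_{C^m}\le h^c,\qquad\|\p_t^jU\|_{C^m}\le h^{\eps j}\quad(1\le j\le m).
\end{gather*}
The exponent $\eps$ can be taken arbitrarily small.
\end{prop}

\pf{proposition~\ref{slow}}
We choose, in this order, $L\gg A$, an integer $n_*\gg L$, $F=4L$, and finally the Whitney ratio $\sigma$. Let $\nu_0=h/r$. Cut $u$ off in time outside $Q_{20}$, and let $u_\nu=k_\nu*u$ be its dyadic pieces in time frequency. Put
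\[
\nu_n=\nu_0h^{-n/2n_*},\qquad\rho_0=h^{\eps'},\qquad\rho_{n+1}=\rho_n^{\theta/4}.
\]
Here $\theta$ comes from proposition~\ref{lin} with $\eta\ll c$, and $\eps'$ is small. Let $I_Q$ be the time interval of $Q$, and let $Y(Q)$ be the $L^2\times\dot H^{-1}$ norm on its base. Define
\[
\mathcal X_n^2=\sum_{Q,\nu}\frac1{d_Q}\int_{I_Q}\|u_\nu[t]\|^2_{Y(Q)}\,dt .
\]
The sum is over the cubes meeting $Q_{1+2^{-n}}$ and over $\max(\nu_n,\rho_n/d_Q)\le\nu\le\nu_0^3$.

The energy bound gives $\mathcal X_0\le C$. On the same cubes, frequencies above $\nu_0^3$ would contribute at most $\nu_0^{-2}$ to $\mathcal X_n^2$. This follows from $u_t\in L^\infty L^2$ and $u_{tt}\in L^\infty H^{-2}$, which hold in scaled norms.

\step{1: We prove $\mathcal X_{n+1}\le h^c\mathcal X_n+h^{-1}\nu_0^{-1}$ for $n<n_*$.}
Fix $\nu\ge\nu_{n+1}$ and set $\rho=\rho_n^{1/2}$. Consider a cube with $\nu d_Q\gtrsim\rho$ and a base time $t_Q\in I_Q$. Let $g(s)=u[t_Q+s]$. Split $g=g^<+g^>$ at the time frequency $\nu_Q=C\max(\nu_n,\rho_n/d_Q)$. The ratio $\nu_Q/\nu$ is at most a positive power of $h$.

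By \eqref{D3}, both $g(s)$ and $g^<(s)$ stay within $\delta=h^c$ of $(v_Q,0)$ for $|s|\le h^{-c}d_Q$. Beyond this range the kernels are $O(h^\infty)$. We apply lemma~\ref{flow} on a fixed dilate of $Q$. We take for $\mu$ a large power of $\nu_0$, and then $\gamma$ so small that $\mu^\gamma\le\delta^{-1/2}$. Up to an arbitrarily large power of $1/\nu_0$,
\[
u(\cdot+s)=\cS g(s)=\cS g^<(s)+\Lambda g^>(s)+O_{\cY}\big(h^c\|g^>(s)\|_Y\big).
\]
By lemma~\ref{flow}(b), $\|\p_s^j\cS g^<\|_{\cY}\le C\nu_Q^j$, up to an order as high as we wish. So this term is negligible after integration against $k_\nu$. Thus $u_\nu=\phi_Q+z_Q$, with $\cL_{v_Q}\phi_Q=0$ and $z_Q$ bounded by $h^c\,|k_\nu|*\|g^>\|_Y$ at $s=0$. Choosing $t_Q$ by averaging, and summing, we get
\begin{equation}\label{z}
\sum_Q\frac1{d_Q}\int_{I_Q}\|z_Q[t]\|_{Y(Q)}^2+\nu^{-2}\|\p_tz_Q(t)\|_{L^2}^2\,dt\le\rho^{-C}\big(h^c\mathcal X_n+\nu_0^{-1}\big)^2 .
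\end{equation}
For the term $\p_tz_Q$, write $k_\nu=k'*\beta$ with $\beta$ a bump of width a small multiple of $\rho/\nu$. Argue with $k'$, and then convolve with $\beta$.

Let $\chi$ be a cut-off between the regions used for $\mathcal X_{n+1}$ and $\mathcal X_n$, and set $W=\chi\sum\chi_Q\phi_Q$. Up to $O(h^\infty)$, the function $w=\chi u_\nu$ has time frequency comparable to $\nu$. On overlaps, $\psi=\phi_Q-\phi_{Q'}$ equals $z_{Q'}-z_Q$ and solves $\cL_{v_Q}\psi=(\cL_{v_{Q'}}-\cL_{v_Q})\phi_{Q'}$. The scaled coefficients of this difference are $O(h^c)$, as are those of $\cL_v-\cL_{v_Q}$.

Multiplying the equations by $\phi_Q$ and by $\psi$, with cut-offs, bounds their spatial gradients by their time derivatives and $L^2$ norms. So \eqref{z} controls the commutators with the $\chi_Q$. The commutator with $\chi$ adds $\rho^{-C}\|u_\nu\|_{L^2}\le\rho^{-C}\nu_0^{-1}$. In the original variables, the quantity $\mathcal E$ of proposition~\ref{lin} is therefore at most $\rho^{-C}(h^c\mathcal X_n+\nu_0^{-1})$, with an absolute exponent $C$.

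The proposition now bounds the $L^2$ part of $\mathcal X_{n+1}$. The $H^{-1}$ part follows from \eqref{z} and from $\|\p_t\phi_Q\|_{L^2H^{-1}}\le C\|\phi_Q\|_{L^2}$, which holds because $\p_t^2\phi_Q\in L^2H^{-2}$. Since $\eta$ and $\eps'$ are much smaller than $c$, the claim follows.

\step{2: Choice of the windows.}
Iterating gives $\mathcal X_{n_*}^2\le h^{-5}r^2$. Split time into intervals of length $r$. Let $\mathcal Z$ consist of those which contribute more than $r^{5/2}$, together with a few neighbours. There are at most $Ch^{-5}r^{-1/2}\le h^A/r$ of them. On the cubes of the statement and their neighbours we then have, in scaled norms,
\begin{equation}\label{low}
\|u-u^<\|_{L^2}\le r^{1/8},\qquad\|\p_t^ju^<\|_{L^2}\le C_j\rho_{n_*}^j\quad(j\ge1).
\end{equation}

\step{3: Spatial regularity.}
We work in scaled variables. Let $\beta$ be a time mollifier of fixed width, and let $S_R$ be a spatial mollifier at scale $1/R$, both with many vanishing moments. By \eqref{low} and interpolation with the energy bounds, $u=\beta*u+O_{\cY}(r^c)$.

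Let $R_0=h^{-\eta'}$ and $R_{n+1}=R_n^2$. Let $\alpha_n$ be the supremum of $\|g-S_{R_n}g\|_Y$ over the data $g=u[t]$ on our cubes. The family of cubes loses a few layers at each step. By lemma~\ref{flow},
\[
u=\beta*\cS(S_{R_n}g)+\beta*\Lambda(g-S_{R_n}g)+O_{\cY}(h^c\alpha_n+r^c).
\]
The first term has $\cH^j$ norms $O(R_n^j)$. The second solves $\cL_{v_Q}\phi=0$ and has all its time derivatives bounded in $L^2$. By elliptic regularity it is bounded in every $C^j$. Hence $\alpha_{n+1}\le C(h^c\alpha_n+r^c)$.

After a number of steps independent of $\eta'$, we have $\alpha_n\le r^c$. The wave map $U_Q=\cS(S_{R_n}g)$ then satisfies
\[
\|U_Q-u\|_{L^2}\le r^c,\qquad\|U_Q\|_{C^k}\le C_kh^{-C\eta'k}\quad\text{for all }k\ge1 .
\]
Write $\rho_{n_*}=h^{2\eps}$, and choose $\eta'$ small in terms of $\eps$ and $m$. Interpolation with \eqref{low} and \eqref{D3} gives the stated bounds for $U_Q$. It also shows that neighbouring $U_Q$ differ by $r^c$ in $C^{2m+2}$. We take $U=\pi(\sum\chi_QU_Q)$.\fin

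\subsection{A bubble tree inside a charged neck is static}\label{s42}

Let $\eps_*$ be a small constant depending on $N$. Given $B$, we change the unit of length so that the radius $r$ of proposition~\ref{slow} becomes $h^{-B}$. We say that $p=(t_p,x_p)$ is a {\it neck point} if, at time $t_p$,
\[
d\approx|x-x_p|\quad\text{and}\quad|x-x_p||\nabla v|\le\eps_*\qquad\text{for }1\le|x-x_p|\le h^{-B}.
\]

\begin{prop}\label{rigid}
Given $P,P'\ge1$, there are exponents $b_1,\dots,b_n$, $B$ and $A\ge10$ such that the following holds for $h$ small. Let $p$ be a neck point to which proposition~\ref{slow} applies. Assume that for each $i$ there is a neck point $p_i$ with
\[
t_{p_i}-t_p\ge h^{-b_i},\qquad|p_i-p|\le h^{-b_i-12}.
\]
Then there are $q\ge0$ and a Lorentz frame centred at $p$, with velocity $O(h^c)$, in which:
\begin{enumerate}
\item[(a)] for $C\le R\le h^{-P'}$ and $|t|\le CR$, in polar coordinates $(|x|,\alpha)$,
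\[
\Big\|\,|U_t|+\frac{|\p_\alpha U|}{|x|}+\Big||\nabla U|-\frac q{|x|}\Big|\,\Big\|_{L^2(\A_R)}\le CR^{-3/4};
\]
\item[(b)] if $q\ge h^P$, then $|U_t|\le h^{P'}$ on $Q_{h^{-P'}}\cap\{d\ge h^{P'}\}$.
\end{enumerate}
\end{prop}

\pf{proposition~\ref{rigid}}
The integer $n$ depends only on $E$ and $N$, and is fixed in step 5. We take
\[
P+P'\ll b_n\ll\dots\ll b_1\ll B\ll A .
\]
Errors $O(h^{A/4})$ are then negligible, and we omit them. By \eqref{D1}, the vectors $p_i-p$ have velocity $O(h^c)$. Choose the frame in which $p=0$ and $p_1=(T_1,0)$, and write $p_i=(T_i,x_i)$. Since $\eps\ll c$, the bounds on $U$ hold in this frame up to constants.

\step{1: A three circles inequality.}
Let $\psi$ be $U_t$ or a difference $U(\cdot+T)-U$, and set
\[
\|\psi\|_R=\sup_{|t|\le Rh^{-\eps/2}}\big(R^{-1}\|\psi(t)\|_{L^2(\A_R)}+\|\nabla\psi(t)\|_{L^2(\A_R)}\big).
\]
Suppose that the maps involved satisfy the neck bounds at $t=0$ for $R_0\le|x|\le2R_1$. If $\operatorname{dist}(\beta,\mathbb Z)\ge\frac14$ and $0<\beta\le n+2$, we claim that
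\begin{equation}\label{three}
R^\beta\|\psi\|_R\le C\big(R_0^\beta\|\psi\|_{R_0}+R_1^\beta\|\psi\|_{R_1}\big)\qquad(R_0\le R\le R_1).
\end{equation}

Let $\psi_j=(|x|h^{-\eps/2})^j\p_t^j\psi(0,\cdot)$. By proposition~\ref{slow}, $\psi_j$ is negligible when $j$ is within a few units of $m$. By Taylor's formula, $\|\psi\|_R$ is therefore equivalent to the sum of the corresponding norms of the $\psi_j$. In particular, enlarging the time window by a constant factor changes it by a constant factor.

We have $\Box\psi=\mathsf a\cdot\p\psi+\mathsf b\psi$, with $|x||\mathsf a|+|x|^2|\mathsf b|\le C\eps_*$. Each application of $|x|\p_t$ to these coefficients gains $h^\eps$. Fourier transform on the cylinder gives, for compactly supported $f$,
\[
\big\||x|^{\beta+j}(|f|+|x||\nabla f|)\big\|_{L^2(dx/|x|^2)}\le C\big\||x|^{\beta+j+2}\Delta f\big\|_{L^2(dx/|x|^2)},
\]
with an absolute constant. Apply this to a cut-off of $h^{-\eps j/2}\p_t^j\psi$, and sum in $j$. On the right, $\psi_j$ appears with the factor $C\eps_*$, and every other $\psi_i$ with a factor $O(h^{\eps/2})$. These terms are absorbed, and \eqref{three} follows.

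The same expansion gives $U(\cdot+T)-U=T(1+\frac T2\p_t+\cdots)U_t$. Here $T\p_t$ has size $O(h^{\eps/2})$ in the norm $\|\cdot\|_R$ when $R\ge T$. Hence
\begin{equation}\label{diff}
\|U(\cdot+T)-U\|_R\approx T\|U_t\|_R\qquad\text{for }R\ge T .
\end{equation}

\step{2: Proof of (a).}
The difference $w=U(\cdot+T_1)-U$ is bounded at a fixed radius. At $R_1=h^{1-B}$ it is at most $CT_1/R_1\le R_1^{-3/4}$. By \eqref{three} and \eqref{diff}, $\|U_t\|_{T_1}\le CT_1^{-7/4}$. Applying \eqref{three} to $U_t$, we get
\begin{equation}\label{74}
\|U_t\|_R\le CR^{-7/4}\qquad(C\le R\le T_1).
\end{equation}
So $U(0,\cdot)$ satisfies the hypotheses of lemma~\ref{neck}. That lemma and \eqref{74} give (a).

\step{3: If $q\ge h^P$, then $|x_i|\le h^{-3P}$.}
Let $i\ge2$, and suppose that $|x_i|\ge1$. Using \eqref{three} about $p_i$, we see that \eqref{74} and lemma~\ref{neck} apply there too, with some charge $q'$. For $w=U(\cdot+T_i)-U$ we have $\|w\|_{T_1}\le T_1^{-3/2}$. So \eqref{three} gives $\|w\|_R\le C(|x_i|/R)^{3/2}$ for $C|x_i|\le R\le T_1$. At $R=|x_i|h^{-3P}$ we obtain
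\[
h^{4P}\le\frac{q|x_i|}R\lesssim\Big\|\frac q{|x|}-\frac{q'}{|x-x_i|}\Big\|_{L^2(\A_R)}\lesssim h^{9P/2}+R^{-3/4}.
\]
This proves the claim.

\step{4: Decay to high order.}
Let $R_0=Ch^{-3P}$ and $\beta_i=i+\frac34-\frac{i-1}{2n}$. We show by induction that
\[
R_0\|U_t\|_R\le C(R_0/R)^{\beta_i}\qquad(R_0\le R\le T_i).
\]
The case $i=1$ is \eqref{74}. Let $w=U(\cdot+T_{i+1})-U$ and $\beta=\beta_i-\frac1{2n}$. As $b_{i+1}\ll b_i$, \eqref{diff} gives $\|w\|_{T_i}\le(R_0/T_i)^\beta$. By step 3, \eqref{three} applies to $w$ on $[R_0,T_i]$, and $\|w\|_{R_0}\le C$. Hence
\[
T_{i+1}\|U_t\|_{T_{i+1}}\le C(R_0/T_{i+1})^\beta .
\]
Applying \eqref{three} to $U_t$ with the exponent $\beta+1=\beta_{i+1}$ completes the induction.

Put $T=T_n/10$. By interpolation we obtain
\begin{equation}\label{far}
|U_t|+T|\p U_t|\le T^{-n/4}\quad\text{for }T/2\le|x|\le4T,\ |t|\le Th^{-\eps/3}.
\end{equation}

\step{5: Unique continuation into the tree.}
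We return to the frame of section~\ref{s3}, and we call $\phi$ the derivative $U_t$ of the previous steps. It solves the linearized equation, so
\[
|\Delta\phi|\le C_0(\varrho|\nabla\phi|+\varrho^2|\phi|)+|\phi_{tt}|+C|\phi_t|/d,
\]
with $C_0$ depending only on $N$. Fix $M=\max(M_0,5/\eps_0)$, and take $\eta\ll\eps$ in lemma~\ref{carl}. Let
\[
Z(t)=\int_{B_T\cap\{d\ge h^{A/2}\}}d^{-4}|\phi|^2e^\Psi\,dx .
\]
It is bounded, since $|\phi|\le C/d$. Apply lemma~\ref{carl} to $\phi$, cut off at $|x|\approx T$ and at $d\approx h^{A/2}$. The outer term is bounded by \eqref{far}, and the inner one is negligible by \eqref{weight}.

At fixed $x$, Taylor's formula bounds $d^2|\phi_{tt}|+d|\phi_t|$ by $Ch^{\eps/4}$ times the quadratic mean of $\phi$ over $|s-t|\le dh^{-\eps/4}$. On that interval $d$ and $e^\Psi$ vary by bounded factors. Summing over the dyadic values of $d$, we find
\[
Z(t)\le h^{\eps/4}\sup_{|s-t|\le CTh^{-\eps/4}}Z(s)+h^{-1}T^{-n/2}.
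\]
Boundedly many iterations stay within the window of \eqref{far}. They give $Z(t)\le Ch^{-1}T^{-n/2}$ for $|t|\le T$. On $\{d\ge1/T\}$ we have $d^{-4}e^\Psi\gtrsim T^{-4ME-4}$. We fix $n\ge8ME+20$, so that $\int|\phi|^2\le T^{-1}$ on that region. Since $b_n\gg P'$, interpolation gives (b).\fin

\section{Energy quantization for wave maps}\label{s5}

We now take $u=u_n$ as in theorem~\ref{main}, with $n$ large. Constants may depend on $X$ and on the cylinder. The energy on time slices is bounded near the cylinder. For a constant vector $V$ put $K_V(p,\rho)=\rho^{-1}\int_{Q_\rho(p)}|Vu|^2$. All vectors $V$ below lie in a compact set of time-like vectors.

The energy current of the rest frame of $V$ is divergence free and has density comparable to $e$. It is parallel to $V$ up to $O(|Vu||\p u|)$. So {\it energy is transported along $V$}, up to a constant factor and an error $O(\sqrt{K_V})$.

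\subsection{Polynomial smallness of the kinetic energy}

\begin{lemma}\label{tilt}
Given $\eps_1,\delta>0$, there is $j_0$ such that, for $n$ large and for $t$ outside a set of measure $\delta$, the following holds. If $j\ge j_0$ and $B_{2^{-j}}(x)$ has energy at least $\eps_1$ at time $t$, then there is $V$ with
\[
K_V((t,x),\rho)\le j^{-1/3}\qquad\text{for all }\rho\le2^{-j/2}.
\]
\end{lemma}

\pf{lemma~\ref{tilt}}
Let $G$ be the set of times at which the maximal function of $t\mapsto\int|Xu|^2dx$ is below a small constant. Its complement has measure $o(1)$. At these times $K_{X(p)}(p,\rho)$ is small for all $\rho\le\rho_0$.

Let $\mathcal C_a(p)$ be the forward cone with vertex $p$, axis $X(p)$, aperture $a$ and height $\rho_0$. Fix $a$ so that $\mathcal C_{3a}$ is time-like, and fix $\sigma\ll a$. For $t\in G$, choose successively disjoint discs $B_{\lambda_i}(x_i)$ of least radius with energy $\eps_1/C$. There are boundedly many. Any disc $B_\rho(x)$ with that energy has $|x-x_i|\le2\rho$ and $\lambda_i\le\rho$ for some $i$.

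Let $S_i$ be the scaling field with vertex $p_i=(t,x_i)$. Integrate \eqref{mono} against a conical cut-off. With both integrals restricted to $s-t\ge\lambda_i/\sigma$, we get
\[
\int_{\mathcal C_a(p_i)}\frac{|S_iu|^2}{(s-t)^3}\le C+C\int_{\mathcal C_{2a}(p_i)\setminus\mathcal C_a(p_i)}\frac e{s-t}.
\]
By transport, at time $s$ there is energy $\gtrsim\eps_1$ within $C\sigma(s-t)$ of the axis. So the last integral is at most
\[
C\int\frac{ds}{s-t}\iint_{|y-y'|\approx s-t}e(s,y)e(s,y')\,dy\,dy' .
\]
Its integral in $t$ is bounded by $CE^2$.

It follows that for each dyadic integer $L$ there is $r\in[2^{-2L},2^{-L}]$ for which
\[
f_L(s)=\frac1r\int_{G\cap[s-4r,s-r]}\ \sum_{\lambda_i\le\sigma r}\ \int_{\mathcal C_a(p_i)\cap\{s\}}\frac{|S_iu|^2}{r^2}\,dy\,dt
\]
has integral at most $C/L$. Remove from $G$ the times at which the maximal function of $f_L$ exceeds $L^{-1/2}$ for some $L\ge j_0/16$. Remove also those at which the maximal function of $\mathbf 1_{G^c}$ exceeds $\frac1{20}$. The total measure removed is $O(j_0^{-1/2})+o(1)$.

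Let $p=(s,x)$ be as in the statement, with $s$ a remaining time and $8L\le j<16L$. At least half of the times $t\in[s-3r,s-2r]$ lie in $G$. For each of them, backward transport gives a vertex $p_i$ with $\lambda_i\le\sigma r$ and $p\in\mathcal C_{a/2}(p_i)$. Let $V$ be the average of the vectors $S_i(p)/r$ over these times. By convexity, $K_V(p,\rho)\le CL^{-1/2}+C(\rho/r)^2$ for $\rho\le2^{-4L}$.\fin

\subsection{Necks carry no charge}

Fix $\eps_1$ small compared with $\eps_0$ and $\eps_*^2$, and let $h_j=j^{-1/4}$. We call $(t,x)$ a {\it $(j,a,B)$-neck} if, at time $t$:
\begin{itemize}
\item the {\it inner disc} about $x$, of radius $2^{-j}h_j^a$, has energy greater than $\eps_1$;
\item its complement in the {\it outer disc}, of radius $2^{-j}h_j^{-B}$, has energy at most $\eps_1$.
\end{itemize}
Let $\osc_j(t,x)$ be the largest quadratic mean oscillation of $u$ on the cubes $Q_{2^{-j-2}}(t,y)$ with $y\in x+\A_{2^{-j}}$.

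\begin{lemma}\label{charge}
For every $P$ there is $B$ with the following property. For every $\delta>0$ there is $j_0$ such that, for $n$ large and $t$ outside a set of measure $\delta$, every $(j,B,B)$-neck with $j\ge j_0$ satisfies $\osc_j(t,x)\le h_j^P$.
\end{lemma}

\pf{lemma~\ref{charge}}
We use induction on $\mathsf m\in\eps_1\mathbb N$, proving the lemma for necks whose outer disc has energy at most $\mathsf m$. For $\mathsf m=\eps_1$ there are none. Assume it for $\mathsf m$ and all $P$, and consider an outer disc with energy in $(\mathsf m,\mathsf m+\eps_1]$. Let $P\ge10$ and $a=100P$. The exponent $P'$ is chosen in step 3, and it determines $B\ge a$ through proposition~\ref{rigid}.

\step{1: Proposition~\ref{rigid} applies to the $(j,a,B)$-necks.}
Write $h=h_j$. Lemma~\ref{tilt} gives \eqref{hyp} in the rest frame of $V$, at every scale up to $2^{-j/2}/C$. We choose this scale so that the unit of length of section~\ref{s42} is $C2^{-j}h^a$. For each time interval of that scale, boundedly many such cubes contain all the necks at the times allowed by lemma~\ref{tilt}.

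In these cubes, every $(j,a,B)$-neck is a neck point, whatever its time. Indeed, on the original slice the energy conditions give $d\approx|y-x|$ and $|y-x||\nabla v|\le C\sqrt{\eps_1}$, by \eqref{D1} and \eqref{D3}. Both bounds persist along $V$ for times $O(|y-x|)$.

By \eqref{D2}, the necks with time in $\mathcal Z$ are covered by $Ch^A/r$ balls of relative radius $Cr$. So their original times have measure $O(h^A)$. Next, tile space-time by cubes of side $h^{-b_i-11}$. In each time layer, boundedly many tiles contain necks. A neck with no point $p_i$ as in proposition~\ref{rigid} lies within time $Ch^{-b_i}$ of the last neck in its tile. Such times have measure $O(h^{10})$. As $\sum h_j^{10}<\infty$, we may discard all these times for all $j\ge j_0$.

\step{2: The charge is almost constant along a neck.}
Each remaining neck now has a charge $q$. By proposition~\ref{rigid}(a),
\begin{equation}\label{oscq}
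\osc_j\le C(q+h^{a/4}).
\end{equation}
Take $2^{-j}$ as the unit of length. By interpolation, $\mathsf L=\p^\alpha U\cdot\p_\alpha U$ equals $q^2/|x|^2+O(h^{a/4})$ in $C^1$ at distance comparable to $1$ from the axis. For the function $q^2/|x|^2$ one has the Lorentz invariant identity
\[
4\mathsf L^3=q^2\,\p^\alpha\mathsf L\,\p_\alpha\mathsf L .
\]
Consider two necks at the same time, with indices $j$ and $j+1$ and centres $O(h^a)$ apart. Their maps $U$ both approximate $u$, so they agree up to $O(h^{a})$ in $C^2$ on a common ball. The identity shows that their charges differ by $O(h^P)$.

Let $\lambda>0$ be the infimum of the radii of the discs, inside our outer disc, with energy greater than $\mathsf m$. Suppose that $\lambda$ is less than a tenth of the inner radius, and let $x'$ be the centre of such a disc of radius less than $2\lambda$. This disc meets the inner disc. Moreover $(t,x')$ is an $(i,a,B)$-neck for every $i>j$ with $2^{-i}h_i^a\ge2\lambda$. Passing to the last such $i$ changes the charge by at most $C\sum_{i\ge j}h_i^P\le Ch_j^{P-4}$.

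Since $P$ is arbitrary, \eqref{oscq} reduces the lemma to the following claim: {\it if no disc of radius $h^a/10$ in the outer disc has energy greater than $\mathsf m$, then $q\le Ch^P$.}

\step{3: The residue formula.}
We keep $2^{-j}$ as the unit, and we assume $q\ge h^P$. Define powers of $h$ by $\rho_1=h^{2a}$ and the following rule. Given $\rho_l$, apply the induction hypothesis with the accuracy $\rho_l^{12}$. Then take $\rho_{l+1}\le\rho_l^{20}$ so small that the annulus between $\rho_{l+1}$ and $\rho_l$ is as long as that hypothesis requires at the radius $\sqrt{\rho_l\rho_{l+1}}$. Stop at $l_*$, large in terms of $E/\eps_1$.

At time $t$, take a maximal family of disjoint discs of radius $\rho_{l_*}$ with energy greater than $\eps_1$. They all meet the inner disc, and there are boundedly many. By the pigeonhole principle there is $l<l_*-1$ such that:
\begin{itemize}
\item no distance between their centres lies in $[\rho_{l+1}/10,10\rho_l]$;
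\item about each centre, $B_{\rho_l}\setminus B_{\rho_{l+1}}$ has energy at most $\eps_1$.
\end{itemize}
Keep one centre $y_i$ in each cluster. Outside the discs $B_{\rho_{l+1}}(y_i)$ we have $d\gtrsim\rho_{l_*}$.

We choose $P'$ so large that $h^{P'}$ is a high power of $\rho_{l_*}$. Let $f$ be the restriction of $U$ to the original time slice, written in the spatial coordinate $z$ of the frame of proposition~\ref{rigid}. By part (b) of that proposition and interpolation, $f$ is harmonic outside these discs, up to an error as small as any prescribed power of $\rho_{l_*}$. To the same accuracy, $\Phi=f_z\cdot f_z$ is holomorphic there. By part (a),
\[
\oint_{|z|=1}z\,\Phi\,dz=\frac{i\pi}2q^2+O(h^{a/4}).
\]

Lemma~\ref{neck} applies to $f$ about each $y_i$, between the radii $C\rho_{l+1}$ and $\rho_l/C$, and gives a charge $q_i$. The disc $B_{\rho_l}(y_i)$ has energy at most $\mathsf m$. So the induction hypothesis, with interpolation, gives $q_i\le C\rho_l^3$. By lemma~\ref{neck} again, the energy of $f$ on the annulus of radius $\rho_l^4$ about $y_i$ is at most $C\rho_l^{9/2}$. On some circle in this annulus,
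\[
\Big|\oint z\,\Phi\,dz\Big|\le C\rho_l^{1/2}\le Ch^a .
\]
Cauchy's theorem now gives $q^2\le Ch^{a/4}$, which proves the claim.\fin

\subsection{End of the proof}

\pf{theorem~\ref{main}}
Let $d_0$ be the scale of section~\ref{s3} for $u_n$, in the original frame. Set
\[
\Gamma_n(t)=\sum_j2^j\int_{|s-t|\le2^{-j}}\int_{\{d_0(s,\cdot)\approx2^{-j}\}}|Xu_n|^2 .
\]
Its integral tends to zero. Let $G_n$ consist of the times allowed by lemma~\ref{tilt} and by lemma~\ref{charge} with $P=4$, at which $\Gamma_n$ and the maximal function of $\int|Xu_n|^2dx$ are both at most $\|Xu_n\|_{L^2}$. Let $t_n\in G_n$.

\step{1: Bubble tree decomposition.}
This step is classical, see \cite{Pa} and \cite[Section 3]{Gr}, and does not depend on the target. At every point and scale on the slice $t_n$, the rescaled maps have a time-like derivative tending to zero in $L^2_{loc}$. Where the energy is below $\eps_0$, \eqref{split}, with $X$ in place of $\p_t$, gives strong convergence in $H^1$. The limit is invariant along the vector field and is smooth by elliptic regularity. The convergence holds on each time slice, because local energies are Lipschitz in time.

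At vanishing scales the limits extend across their finitely many singular lines \cite{SU}. They are constants or solitons, and each soliton uses energy at least $\eps_0$. Extracting them successively gives $a_n^i$, $\lambda_n^i$ and $\omega^i$. There remain finitely many necks, each surrounding a soliton. Given $\eta>0$, we trim the necks by a large constant factor. For $n$ large their outer radii are then at most $\eta$, and so is the energy $e_j$ of each of their dyadic annuli $\A_{2^{-j}}$. We must show that $\sum e_j$ is small.

\step{2: Analysis of a neck region.}
The indices $j\le j_0$ contribute at most $j_0\eta$. For $j>j_0$ we use the frame of lemma~\ref{tilt}. By \eqref{slice} and transport, $H\le\eta_0$ at the radii of the neck below $2^{-j/2}/C$. So \eqref{d1} gives
\begin{equation}\label{crude}
e_j\le C\min\big(\eta,\ j^{-1/3}+2^{-k}\big),
\end{equation}
where $k$ is the number of dyadic scales between $2^{-j}$ and the nearest end.

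Cut the neck into boundedly many annuli of energy at most $\eps_1$. By \eqref{crude}, the indices within $B\log_2j$ of a cut or of an end contribute at most $C\sqrt\eta$. Every other index gives a $(j,B,B)$-neck, so $\osc_j\le1/j$.

Let $\kappa_j^2$ be $2^j\int|Xu_n|^2$ over the cubes which define $\osc_j$. On them $d_0\approx2^{-j}$, so $\sum\kappa_j^2\le\Gamma_n(t_n)$. Apply \eqref{cacc} in the rest frame of $X$, frozen at the centre of the neck. This gives
\[
e_j\le\tfrac1{10}(e_{j-1}+e_j+e_{j+1})+C(\kappa_j^2+j^{-2}).
\]
Summing, we obtain
\[
\sum_je_j\le Cj_0\eta+C\sqrt\eta+C\,\Gamma_n(t_n)+C|\log\eta|^{-1}.
\]
We let $n\to\infty$ and then $\eta\to0$.\fin

\section{Application to soliton resolution}

\pf{theorem~\ref{cone}}
The energy on the slices of the cone is monotone and bounded. So the flux through the lateral boundary between times $a$ and $b$ tends to zero when both tend to $0$ (resp.\ to $\infty$). As in \cite[Section 3]{ST2}, integrate \eqref{mono} with the vertex moved to $(-a,0)$:
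\[
\int_a^b\!\!\int_{|x|\le t}\frac{|S_au|^2}{\varsigma_a^3}\le CE+C(b/a)^{1/2}\,\mathrm{Flux}[a,b].
\]
Let $b/a\to\infty$ slowly enough that the right side stays bounded. By the pigeonhole principle there are scales $s_n$, with $a\ll s_n\ll b$, such that $u_n=u(s_n\cdot)$ satisfies $Su_n\to0$ in $L^2_{loc}$ of the open cone.

The weak limit is self-similar and has finite energy. It is smooth away from finitely many rays, and these are removable \cite{SU}. It is therefore constant \cite[Section 4]{ST2}, see also \cite{Gr}.

Apply theorem~\ref{main} with $X=S$ on an increasing finite family of cylinders exhausting $\{1\le t\le2,\ |x|<t\}$, with summable values of $\delta$. Each soliton has energy at least $\eps_0$, so their number stabilizes. A diagonal argument concludes the proof. The velocity of $\omega^i$ is that of $S$ at the concentration point, namely $\lim a_n^i/t_n$.\fin

\appendix
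\section{Two estimates for elliptic equations}

\begin{lemma}\label{neck}
Let $f:B_{r_1}\setminus B_{r_0}\to N$ satisfy $|x||\nabla f|\le C\eps_*$. Put $\mathsf w(R)=(r_0/R)^{3/4}+(R/r_1)^{3/4}$, and assume that
\[
R\,\|\Delta f-\II(f)(\nabla f,\nabla f)\|_{L^2(\A_R)}\le C\mathsf w(R)\qquad\text{for all }R.
\]
Then there is $q\ge0$ with
\[
\Big\|\frac{|\p_\alpha f|}{|x|}+\Big||\nabla f|-\frac q{|x|}\Big|\Big\|_{L^2(\A_R)}\le C\mathsf w(R).
\]
\end{lemma}

\pf{lemma~\ref{neck}}
Work on the cylinder $s=\log|x|$. Write $f=\bar f(s)+f^\perp$, with $f^\perp$ of zero angular mean. On each unit segment, $\|\Delta f^\perp\|\le C\eps_*\|\nabla f^\perp\|+C\mathsf w$. On non-zero modes the Green function decays like $e^{-|s|}$, while $\mathsf w$ varies at rate $\frac34$ and is at least $1$ at the ends. Hence $\|\nabla f^\perp\|\le C\mathsf w$.

Since $\II(f)$ is orthogonal to $\p_sf$,
\[
|\II(f)(\nabla f,\nabla f)\cdot\bar f'|\le C|\nabla f|^2\min(|\bar f'|,|\nabla f^\perp|)\le C|\bar f'||\nabla f^\perp| .
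\]
So $|\bar f'|$ varies by $O(\mathsf w)$ on each unit segment. We take for $q$ its value in the middle of the cylinder.\fin

\begin{lemma}\label{rellich}
Let $\tau\ne0$ be real. Let $\phi$ be a vector valued function near infinity in $\R^2$ with
\[
|\Delta\phi+\tau^2\phi|\le C|x|^{-2}(|\phi|+|\nabla\phi|),\qquad\int_{\A_R}|\phi|^2\le CR\log^2R .
\]
Assume that $\int g\,(\p_r\pm i\tau)(\sqrt r\,\phi)\,d\alpha\to0$ along dyadic radii, for both signs and for a dense set of test functions $g$ on the complement of a finite subset of $S^1$. Then $\phi$ vanishes near infinity.
\end{lemma}

\pf{lemma~\ref{rellich}}
Cut $\phi$ off near the origin, and let $f=(\Delta+\tau^2)\phi$. By interior estimates $\nabla\phi$ obeys the same growth bound as $\phi$, so $|x|^{5/4}f\in L^2$. The angular modes $\psi_k$ of $\sqrt r\,\phi$ satisfy
\[
\psi_k''+\Big(\tau^2-\frac{k^2-1/4}{r^2}\Big)\psi_k=f_k,\qquad\int^\infty\Big(\sum_k|f_k|^2\Big)^{1/2}dr<\infty .
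\]
The limits $a_k^\pm=\lim e^{\mp i\tau r}(\psi_k'\pm i\tau\psi_k)$ therefore exist. For $r\ge C(1+|k|)$ the coefficient is positive and monotone. So the energy estimate for this equation bounds $\psi_k$ and $\psi_k'$ there, uniformly in $k$. Starting it at radii comparable to $n$, we get
\[
\sum_{|k|\le n}|a_k^\pm|^2\le C\log^2n .
\]
The distributions $\sum a_k^\pm e^{ik\alpha}$ have finite support by hypothesis. For a non-zero distribution with finite support, the last sum grows at least linearly. Hence all the $a_k^\pm$ vanish.

Green's formula against $J_k(\tau r)e^{-ik\alpha}$ now shows that $\hat f=0$ on the circle $|\xi|=|\tau|$. We use Agmon's division theorem \cite[Theorem 3.2]{Ag}: if $\hat f\in H^s$, $s>\frac12$, has zero trace on this circle, then $\hat f/(\tau^2-|\xi|^2)\in H^{s-1}$. It gives a solution $\phi_1$ of $(\Delta+\tau^2)\phi_1=f$ with $|x|^{1/4}(|\phi_1|+|\nabla\phi_1|)\in L^2$. The modes of $\phi-\phi_1$ are multiples of Bessel functions with zero amplitude at infinity, so $\phi=\phi_1$.

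Repeating the argument gains one power of $|x|$ each time. So $\phi$ and $\nabla\phi$ decay faster than every power in $L^2$. A function with this decay which satisfies $|\Delta\phi+\tau^2\phi|\le C|x|^{-1}(|\phi|+|\nabla\phi|)$ vanishes near infinity \cite[Theorem 17.2.8]{Ho}. The Carleman estimate behind that theorem applies componentwise.\fin

\end{document}
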